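\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bL}{\mathbf L}
\newcommand{\bW}{\mathbf W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Stability of Expanding Multi-solitons]{Asymptotic Stability of Expanding Multi-solitons for the Energy-Critical Wave Equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the asymptotic stability, in codimension $N$ and without symmetry, of sums of $N\ge2$ ground states of the equation
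\[
\partial_{tt}u-\Delta u=u^5
\]
in $\R^3$. The solitons have the same sign and sufficiently separated velocities. Their scales grow like $t^{2\mu}$, where $\mu\in(0,\frac12)$ is determined by the limiting velocities through an explicit matrix equation. Perturbations are taken in the energy space of a hyperboloid. For compactly supported data we also show that the solution splits into solitons and a free wave as $t\to\infty$. The main tool is the endpoint reversed Strichartz estimate along the world line of each soliton.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the focusing energy-critical wave equation
\begin{equation}\label{nlw}
\partial_{tt}u-\Delta u=u^5,\qquad x\in\R^3 .
\end{equation}
Its ground state is $W(x)=(1+|x|^2/3)^{-1/2}$, with rescalings $W_\lambda(x)=\lambda^{-1/2}W(x/\lambda)$. For $|v|<1$, let $W^v$ be $W$ contracted by the factor $\sqrt{1-|v|^2}$ in the direction of $v$. Then $W^v(x-vt)$ solves \eqref{nlw}. We ask whether a sum of such solitons is stable forward in time, once the exponential instability of each soliton is removed.

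\subsection{Historical background}

Kenig-Merle \cite{KM} described the dynamics below the energy of $W$. Bounded solutions split into solitons and radiation in the radial case, by Duyckaerts-Kenig-Merle \cite{DKM}, and along a sequence of times in general, by Duyckaerts-Jia-Kenig-Merle \cite{DJKM}. Soliton resolution in $\R^3$ is also the subject of the recent preprint \cite{Conf}, which we do not use.

For one soliton, Krieger-Schlag \cite{KS} and Beceanu \cite{Be} proved conditional asymptotic stability under symmetry assumptions. Krieger-Nakanishi-Schlag \cite{KNS} built a center-stable manifold in the energy space. The scale need not converge there, as the solutions of Krieger-Schlag-Tataru \cite{KST} and Donninger-Krieger \cite{DK} show.

Multi-solitons of the energy-critical equation in dimension five were constructed and classified by Martel-Merle \cite{MM1,MM2}. See Gu-Jendrej-Zhao \cite{GJZ} for multi-bubbles in dimension four. In $\R^3$ the interaction is stronger, because $W$ decays like $|x|^{-1}$. Kadar \cite{Kad} constructed multi-solitons in $\R^3$ with convergent scales, under a compatibility condition on their parameters. These works build special solutions from their behavior at the final time.

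Forward stability is known for related models. Chen-Jendrej \cite{CJ} treated the Klein-Gordon equation, whose solitons decay exponentially. Chen \cite{C1} proved reversed Strichartz estimates for wave equations with several moving potentials, and used them in \cite{C2} for a defocusing equation with potentials. That theory assumes that zero is neither an eigenvalue nor a resonance. For the linearization at $W$, zero is both. To our knowledge, no asymptotic stability result for multi-solitons of the focusing energy-critical wave equation was available in any dimension.

\subsection{The model and main results}

Let $\HH=\{(y^0,y'):(y^0)^2-|y'|^2=1,\ y^0>0\}$ be hyperbolic $3$-space, with origin $o=(1,0)$. A point $y\in\HH$ represents the velocity $y'/y^0$. Inside the forward light cone we write
\[
(t,x)=e^sy,\qquad u=e^{-s/2}w(s,y).
\]
Then \eqref{nlw} becomes the damped equation
\begin{equation}\label{eqw}
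w_{ss}+w_s+Lw=w^5,\qquad L:=-\Delta_\HH-\tfrac34 .
\end{equation}
We solve it for $s\ge0$ with data in $H^1(\HH)\times L^2(\HH)$.

\begin{defn}[Admissible velocities]\label{def:adm}
Let $\xi=(\xi_1,\dots,\xi_N)$ be distinct points of $\HH$, $N\geq2$, and $\theta_{jk}=\dist(\xi_j,\xi_k)$. Set
\[
G_\kappa(r)=\frac{e^{-\kappa r}}{\sinh r},\qquad
\Gamma(\kappa)_{jj}=\kappa,\qquad \Gamma(\kappa)_{jk}=-G_\kappa(\theta_{jk})\quad(j\ne k).
\]
By Lemma \ref{lem:perron} there are a unique $\mu=\mu(\xi)>0$ and a unique unit vector $c=c(\xi)$ with positive entries such that $\Gamma(\mu)c=0$. We call $\xi$ admissible if $\mu<\frac12$, and we put $\gamma=\gamma(\xi)=\frac12-\mu$.
\end{defn}

Admissibility holds if $\sum_{k\ne j}G_{1/2}(\theta_{jk})<\frac12$ for every $j$. For $N=2$ the equation for $\mu$ is
\[
\mu e^{\mu\theta_{12}}\sinh\theta_{12}=1 ,
\]
and every relative speed $\tanh\theta_{12}\ge0.77$ is admissible.

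For $a\in(0,\infty)^N$ let $a^\perp=a-(a\cdot c)c$, and define
\[
\bW_{a,\xi}(y)=\sum_{j=1}^N\frac{r_je^{-\mu r_j}}{\sinh r_j}\,W_{\eps_j}(r_j),\qquad
\eps_j=\frac{a_j^2}3,\qquad r_j=\dist(y,\xi_j).
\]
On the hyperboloid with parameter $s$, this is a sum of solitons with velocities $\xi_j$ and scales $e^s\eps_j$. We fix an admissible $\xi^*$ for the rest of the paper.

\begin{defn}[Multi-soliton neighborhood]
The open set $\cT(\delta,\rho)$ consists of all $(w_0,w_1)\in H^1\times L^2$ for which there are $a,\xi$ with $|a|<\rho$, $\dist(\xi,\xi^*)<\rho$ and
\[
\|w_0-\bW_{a,\xi}\|_{H^1}+\|w_1+\gamma w_0\|_{L^2}+|a^\perp|<\delta|a| .
\]
\end{defn}

The first theorem describes every solution that stays in such a neighborhood.

\begin{thm}[Asymptotic stability]\label{thm:main}
There are $\delta_1,\rho_1,\beta_0>0$ with the following property. Suppose that $w$ solves \eqref{eqw} and is \emph{trapped}, meaning that $(w,w_s)\in\cT(\delta_1,\rho_1)$ on its whole forward interval of existence. Then $w$ is global. There are an admissible $\xi^\infty$, a number $a_\infty\simeq\|w(0)\|_{L^2}$ and $C^1$ functions $a(s),\xi(s)$ such that, with $\gamma_\infty=\gamma(\xi^\infty)$,
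\begin{gather*}
\|w-\bW_{a(s),\xi(s)}\|_{H^1}+\|w_s+\gamma_\infty w\|_{L^2}\lesssim a_\infty e^{-(\gamma_\infty+\beta_0)s},\\
|a(s)-a_\infty e^{-\gamma_\infty s}c(\xi^\infty)|\lesssim a_\infty e^{-(\gamma_\infty+\beta_0)s},\qquad
\dist(\xi(s),\xi^\infty)\lesssim a_\infty e^{-\gamma_\infty s}.
\end{gather*}
\end{thm}

Next, trapping costs only one condition for each soliton. Below, $Y^{[j]}$ is the unstable eigenfunction, cut off and concentrated at the $j$-th soliton of $w_0$; see Section \ref{sec:dec}.

\begin{thm}[Codimension $N$]\label{thm:codim}
There are $\delta_0,\rho_0>0$ such that for every $(w_0,w_1)\in\cT(\delta_0,\rho_0)$ there is $b\in\R^N$, $|b|\lesssim\delta_0\|w_0\|_{L^2}$, for which the solution with data
\[
\Big(w_0,\ w_1+\sum_jb_jY^{[j]}\Big)
\]
is trapped. Any two vectors $b$ giving trapped solutions differ by $O(\|w_0\|_{L^2}^2)$.
\end{thm}

Finally we return to the original variables.

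\begin{thm}[Scattering to a multi-soliton]\label{thm:flat}
Let $w$ be trapped, with data supported in $B(o,r_0)$, and let $\|w(0)\|_{L^2}$ be small depending on $r_0$. Then $u$, extended by zero, is a finite energy solution of \eqref{nlw} for $t\ge2\cosh r_0$. Let $v_j$ be the velocity represented by $\xi_j^\infty$, and let $\mu=\mu(\xi^\infty)$, $c=c(\xi^\infty)$. There are a free wave $u_L$ and centers $x_j(t)=v_jt+O(t^{1/2+\mu})$ such that
\[
\Big\|(u,u_t)-(u_L,\partial_tu_L)-\sum_j(U_j,-v_j\cdot\nabla U_j)\Big\|_{\dot H^1\times L^2}\to0\qquad(t\to\infty),
\]
where
\[
U_j=\lambda_j(t)^{-1/2}W^{v_j}\Big(\frac{x-x_j(t)}{\lambda_j(t)}\Big),\qquad
\lambda_j(t)=\frac{a_\infty^2c_j^2}3\Big(t\sqrt{1-|v_j|^2}\Big)^{2\mu}.
\]
\end{thm}

\begin{rem}
For $r_0$ large, cutting off $\bW_{a,\xi^*}$ gives data in $\cT(\delta_0,\rho_0)$ supported in $B(o,r_0)$, with $|a|$ arbitrarily small. So the solutions in Theorem \ref{thm:flat} exist, with limiting velocities as close as we like to any admissible configuration. The condition $\mu<\frac12$ says that $\lambda_j(t)\ll t$. We do not prove that $b$ is unique, and we do not treat mixed signs or $\mu\ge\frac12$.
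\end{rem}

\subsection{Main ideas}

We start from the method of Chen \cite{C1}. Each moving potential is viewed in its own Lorentz frame, and the wave is measured in $L^2$ along the time-like line of that potential. Such a line crosses a forward light cone once. A signal emitted a time $A$ earlier therefore arrives with a factor $1/A$, and the channels of different potentials decouple.

The zero resonance changes the last step. The following formal computation explains the result, although the proof does not rely on it. Far from its center, $W_\lambda\approx q/|x|$ with $q=\sqrt{3\lambda}$. Because of the resonance, a soliton reacts to an incoming field by changing $q$, at a rate equal to the trace of that field on its world line. In proper time $\tau=e^s$, the retarded fields of the other solitons give
\[
q_j'(\tau)=\sum_{k\ne j}\frac{q_k(e^{-\theta_{jk}}\tau)}{\tau\sinh\theta_{jk}} .
\]
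The gain $1/\tau$ is still present, but it is not integrable. The fastest growing solution is $q=\tau^\mu c$. It outgrows the radiation, and this is the source of stability. The matrix $\Gamma$ is that of resonant point interactions on $\HH$, cf.~\cite{AGHH}.

The proof has three steps. First, we deduce from the endpoint reversed Strichartz estimate an $L^2_t$ local decay estimate at $W$, modulo the zero modes. Used in the rest frame of each soliton on windows of length $A$, it shows that only a fraction $1/A$ of the local term $\int W^4g^2$ of the remainder $g$ survives on average. Second, we derive a virial inequality and an equation for the leading mode. Their errors have the same size as their main terms pointwise in time, and the first step makes them negligible. Third, we combine these with the energy of \eqref{eqw} into a Lyapunov functional for the distance to the leading mode.

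Some further ingredients are borrowed. Decreasing energies in self-similar variables appear in Merle-Zaag \cite{MZ} and in \cite{KM}. The expansion of the energy of projected bubbles follows Rey \cite{Rey} and Bahri-Li-Rey \cite{BLR}. The threshold analysis is in the style of Jensen-Kato \cite{JK}. The topological selection of unstable modes is that of C\^ote-Martel-Merle \cite{CMM}.

\subsection*{Notation}

On both $\R^3$ and $\HH$, $\la\cdot,\cdot\ra$ is the $L^2$ pairing, $\|\cdot\|_p$ is the $L^p$ norm, and $\|\cdot\|=\|\cdot\|_2$. The symbol $O_2(\eta)$ stands for a function with $L^2$ norm $\lesssim\eta$. Implicit constants depend only on $\xi^*$ unless we indicate otherwise. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, and put $\chi_R=\chi(\cdot/R)$.

\subsection*{Organization}

Section \ref{sec:pre} collects standard facts. Section \ref{sec:line} contains the linear estimates along the world line of one soliton. In Section \ref{sec:dec} we decompose solutions near a multi-soliton, and in Section \ref{sec:loc} we prove nonlinear local decay. Theorems \ref{thm:main} and \ref{thm:codim} are proved in Section \ref{sec:boot}, and Theorem \ref{thm:flat} in Section \ref{sec:scat}.

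\section{Preliminaries}\label{sec:pre}

\subsection{Reversed Strichartz estimate and the linearized operator}

We use the following estimate from Beceanu-Goldberg \cite{BG}; see also \cite[Theorem 2.3]{C1}.

\begin{thm}[Endpoint reversed Strichartz estimate]\label{thm:rev}
If $h_{tt}-\Delta h=0$ in $\R^{1+3}$, then
\[
\sup_x\int_\R|h(t,x)|^2\,dt\lesssim\|\nabla h(0)\|^2+\|h_t(0)\|^2 .
\]
\end{thm}

Set $V=5W^4$, $\cL=-\Delta-V$ and $\Lambda W=\frac12W+x\cdot\nabla W$. Note that $\sqrt V\in L^2\cap L^3$. Let $\Pi$ be the orthogonal projection of $L^2(\R^3)$ onto the span of
\[
\varphi_0=\sqrt V\Lambda W,\qquad\varphi_i=\sqrt V\partial_iW\quad(i=1,2,3),
\]
and let $\Pi^\perp=I-\Pi$. The following facts are classical \cite{Rey,DM}. The operator $\cL$ has exactly one negative eigenvalue $-\nu^2$. It is simple, and its normalized eigenfunction $Y$ is radial and decays exponentially with its derivatives. The kernel of $\cL$ in $\dot H^1$ is spanned by $\Lambda W$ and the $\partial_iW$. One has $\la\cL h,h\ra\ge0$ if $\la h,Y\ra=0$, and
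\begin{equation}\label{coer}
\la\cL h,h\ra\ge C^{-1}\|\nabla h\|^2-C\la h,Y\ra^2-C\|\Pi\sqrt Vh\|^2,\qquad h\in\dot H^1 .
\end{equation}

\subsection{Lorentz frames and energy}

Since $-\Delta_\HH\ge1$, we have $L\ge\frac14$, and $\|f\|_L:=\la Lf,f\ra^{1/2}$ is equivalent to the $H^1$ norm.

The rest frame of a point of $\HH$ gives convenient coordinates. If $(r,\vartheta)$ are polar coordinates about that point, put
\[
z=2\tanh(r/2)\,\vartheta,\qquad\Omega=(1-|z|^2/4)^{-1}=\cosh^2(r/2).
\]
The metric is $\Omega^2|dz|^2$ on $\{|z|<2\}$, and $L$ is the conformal Laplacian. With $\tilde f=\Omega^{1/2}f$,
\begin{equation}\label{conf}
Lf=-\Omega^{-5/2}\Delta_z\tilde f,\qquad\|f\|_L=\|\nabla_z\tilde f\|_{L^2(dz)},\qquad\|f\|_6=\|\tilde f\|_{L^6(dz)} .
\end{equation}

On bounded time intervals, solutions of $\zeta_{ss}+\zeta_s+L\zeta=F$ obey the Strichartz estimate \cite{MT,LOS}
\begin{equation}\label{stri}
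\|(\zeta,\zeta_s)\|_{L^\infty(H^1\times L^2)}+\|\zeta\|_{L^5L^{10}}\lesssim\|(\zeta,\zeta_s)(s_1)\|_{H^1\times L^2}+\|F\|_{L^1L^2}.
\end{equation}
The usual contraction argument gives local well-posedness of \eqref{eqw} in $H^1\times L^2$, with $w\in L^5L^{10}$, and propagation at speed one. It also gives an absolute constant $\eta_0>0$ with this property: the lifespan is bounded below on the $\eta_0$-neighborhood of any compact set. The energy satisfies
\begin{equation}\label{energy}
\frac d{ds}\Big(\tfrac12\|w_s\|^2+J(w)\Big)=-\|w_s\|^2,\qquad J(w):=\tfrac12\|w\|_L^2-\tfrac16\|w\|_6^6 .
\end{equation}
We write $J'(w)=Lw-w^5$.

The next lemma plays the role of the comparison of energies on slanted planes in \cite{C1}.

\begin{lem}\label{lem:comp}
Let $\zeta$ solve $\zeta_{ss}+\zeta_s+L\zeta=F$ on $I\times\HH$, where $|I|\le T$. Suppose that $F$ and the data at $s_1\in I$ are supported in $B(o,R)$. Put $\phi=e^{-s/2}\zeta$ and $\mathcal O=\{e^sy:s\in I\}$. Then $1_{\mathcal O}\nabla_{t,x}\phi$ is continuous in $t$ with values in $L^2_x$, and
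\[
\|1_{\mathcal O}\nabla_{t,x}\phi\|_{L^\infty_tL^2_x}+\|1_{\mathcal O}\phi\|_{L^5_tL^{10}_x}\lesssim_{R,T}\|(\zeta,\zeta_s)(s_1)\|_{H^1\times L^2}+\|F\|_{L^1_sL^2_y}.
\]
\end{lem}

\begin{proof}
By scaling take $s_1=0$. If $F=0$, then $\phi$ is the restriction of a free wave on $\R^{1+3}$. Its conserved energy equals the energy flux through $\HH$, which is $\lesssim_R\|(\zeta,\zeta_s)(0)\|_{H^1\times L^2}^2$. The flat Strichartz estimate gives the claim. In general, Duhamel's formula in $s$ writes $\phi$ as an integral of such free waves. Each of them vanishes on one hyperboloid and is multiplied by the indicator of one side of it. This truncation creates no singular term in the gradient, so Minkowski's inequality and dominated convergence apply.
\end{proof}

\subsection{The interaction matrix}

\begin{lem}\label{lem:perron}
The pair $(\mu,c)$ in Definition \ref{def:adm} exists, is unique, and depends smoothly on $\xi$. Moreover $\Gamma(\mu)a\cdot a\simeq|a^\perp|^2$ for $\xi$ near $\xi^*$.
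\end{lem}

\begin{proof}
The symmetric matrix $\kappa I-\Gamma(\kappa)$ has zero diagonal and positive entries elsewhere. By the Perron-Frobenius theorem its largest eigenvalue $m(\kappa)>0$ is simple, and it is the only eigenvalue with a positive eigenvector. The off-diagonal entries have negative derivative in $\kappa$, so $m'<0$. Hence $m(\mu)=\mu$ has exactly one solution, which is smooth in $\xi$. The matrix $\Gamma(\mu)$ is nonnegative with kernel $\R c$.
\end{proof}

Write $G_\kappa^j=G_\kappa(r_j)$. We have $(-\Delta_\HH-1+\kappa^2)G^j_\kappa=4\pi\delta_{\xi_j}$ and $G_\kappa(r)=r^{-1}-\kappa+O(r)$. Define
\[
\omega=\tfrac14-\mu^2,\qquad\Psi_a=\sum_ja_jG_\mu^j,\qquad D_a=\sum_ja_j(G_\mu^j-G_{1/2}^j).
\]
Then $D_a\in H^2\cap L^\infty$. Since $LG^j_{1/2}=4\pi\delta_{\xi_j}$,
\begin{equation}\label{green}
LD_a=\omega\Psi_a,\qquad
\omega\la\Psi_a,G_{1/2}^j\ra=4\pi D_a(\xi_j)=4\pi\big((\Gamma(\tfrac12)-\Gamma(\mu))a\big)_j .
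\end{equation}

\section{Estimates along a Time-like Line}\label{sec:line}

In this section we work in $\R^{1+3}$, in the rest frame of one soliton. For $\operatorname{Im}k\ge0$, let $R_0(k)$ be convolution with $e^{ik|x|}/(4\pi|x|)$, and set $M(k)=I-\sqrt VR_0(k)\sqrt V$ on $L^2(\R^3)$.

\begin{lem}\label{lem:res}
For $0<\operatorname{Im}k\le\nu/2$, $M(k)$ is invertible and $\|\Pi^\perp M(k)^{-1}\|\le C$.
\end{lem}

\begin{proof}
By the limiting absorption principle \cite{Ag}, $M(k)-I$ is compact, is norm continuous on $\operatorname{Im}k\ge0$, and tends to $0$ as $|k|\to\infty$. For $k\ne0$, a null vector of $M(k)$ gives an $L^2$ eigenfunction of $\cL$ with eigenvalue $k^2$ \cite{Ag}. There are no positive eigenvalues \cite{Ka}, so this happens only for $k=i\nu$. It remains to consider small $k$.

The operator $M(0)$ is self-adjoint and Fredholm, and its kernel is the range of $\Pi$. The difference $D=M(k)-M(0)$ has integral kernel $-\sqrt{V(x)}\,m_k(|x-x'|)\sqrt{V(x')}$, where
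\[
m_k(r)=\frac{ik}{4\pi}\int_0^1e^{ikr\theta}\,d\theta .
\]
We have $|m_k|\lesssim|k|$ and $|m_k'|\lesssim|k|^2$. As $k\to0$, $m_k/k\to i/4\pi$ and $m_k'/k^2\to-1/8\pi$ pointwise. In particular $\|D\|\lesssim|k|$. Since $\sqrt V\varphi_i=\partial_i(W^5)$ for $i\ge1$, an integration by parts gives $\|D\varphi_i\|\lesssim|k|^2$. By dominated convergence,
\begin{align*}
k^{-1}\la D\varphi_0,\varphi_0\ra&\to-\frac i{4\pi}\Big(\int V\Lambda W\Big)^2=-\frac i{16\pi}\Big(\int W^5\Big)^2,\\
k^{-2}\la D\varphi_i,\varphi_i\ra&\to-\frac1{12\pi}\iint\frac{W^5(x)W^5(x')}{|x-x'|}\,dx\,dx'\qquad(i\ge1).
\end{align*}
Both limits are nonzero. By reflection symmetry, $\la D\varphi_i,\varphi_l\ra=0$ for $i\neq l$.

Put $d_0=|k|$ and $d_i=|k|^2$ for $i\ge1$. Suppose $M(k)(\psi+\sum\alpha_i\varphi_i)=f$ with $\Pi\psi=0$. Inverting $M(0)$ on the range of $\Pi^\perp$, and pairing with $\varphi_i$, we obtain
\[
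\|\psi\|\lesssim\|f\|+|k|\|\psi\|+\sum_i d_i|\alpha_i|,\qquad d_i|\alpha_i|\lesssim\|f\|+|k|\|\psi\|.
\]
Hence $\|\psi\|\lesssim\|f\|$ for small $k$.
\end{proof}

Call $\phi$ a \emph{test profile} if $|\partial^\alpha\phi|\lesssim_\alpha(1+|x|)^{-2-|\alpha|}$ for all $\alpha$, and $\la\phi,\partial_iW\ra=0$ for $i=1,2,3$.

\begin{thm}[Local decay modulo zero modes]\label{thm:lin}
Let $1\le T\le A$. Let $(h,h_t)\in C([0,T];\dot H^1\times L^2)$ solve $h_{tt}+\cL h=F$, and set
\[
\mathcal M=\|\nabla h(0)\|+\sup_t\big(\|h_t\|+|\la h,Y\ra|\big)+\|F\|_{L^1L^2}.
\]
Then, for every test profile $\phi$,
\begin{equation}\label{lin}
\|\Pi^\perp\sqrt Vh\|_{L^2([0,T]\times\R^3)}\lesssim\mathcal M,\qquad
\|\la h_t,\phi\ra\|_{L^2(0,T)}\lesssim_\phi A^{9/20}\mathcal M .
\end{equation}
\end{thm}

\begin{proof}
Suppose first that $F=0$ and that the data are orthogonal to $Y$. Conservation of energy bounds $\|h_t\|$ for all $t\geq0$, so $\|\sqrt Vh\|$ grows at most linearly. Let $h^0$ be the free wave with the same data. Write $\hat h(k)=\int_0^\infty e^{ikt}h\,dt$ for $\operatorname{Im}k>0$. Duhamel's formula becomes
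\[
M(k)\sqrt V\hat h=\sqrt V\hat h^0 .
\]
Apply Lemma \ref{lem:res} and Plancherel's theorem on the line $\operatorname{Im}k=\eta$, and let $\eta\to0$. By Theorem \ref{thm:rev},
\[
\|\Pi^\perp\sqrt Vh\|_{L^2(\R_+\times\R^3)}\lesssim\|\sqrt V\|\,\|h^0\|_{L^\infty_xL^2_t}\lesssim\|\nabla h(0)\|+\|h_t(0)\|.
\]
In the general case, put $y=\la h,Y\ra$. Duhamel's formula and Minkowski's inequality extend this bound to $h-yY$. Multiplying $y''-\nu^2y=\la F,Y\ra$ by $y$ and integrating gives $\|y\|_{L^2(0,T)}\lesssim\mathcal M$. This proves the first estimate.

For the second, let $R=A^{1/5}$ and
\[
\phi_R=\chi_R\Big(\phi-\alpha_0\Lambda W-\sum_i\alpha_i\partial_iW\Big),
\]
with coefficients chosen so that $\phi_R$ is orthogonal to $\Lambda W$ and to each $\partial_iW$. Since $\la\chi_R\Lambda W,\Lambda W\ra\simeq R$, we have $|\alpha_0|\lesssim R^{-1}\log(2R)$. Also $|\alpha_i|\lesssim R^{-1}$. Therefore
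\[
\|\phi-\phi_R\|\lesssim R^{-1/2}\log(2R),\qquad\|\phi_R\|_{H^2}\lesssim1 .
\]
The functions $\phi_R/\sqrt V$ and $\cL\phi_R/\sqrt V$ lie in the range of $\Pi^\perp$ and have norm $O(R^2)$. By the first estimate, $\theta=\la h,\phi_R\ra$ is $O(R^2\mathcal M)$ in $L^2(0,T)$, and $\theta''$ is $O(R^2\mathcal M)$ in $L^2+L^1$. On a unit interval, $\|\theta'\|_{L^2}\lesssim\|\theta\|_{L^2}+\|\theta''\|_{L^1}$. Summing the squares gives $\|\theta'\|_{L^2(0,T)}\lesssim R^2\mathcal M$. Hence
\[
\|\la h_t,\phi\ra\|_{L^2(0,T)}\lesssim\big(R^2+A^{1/2}R^{-1/2}\log(2R)\big)\mathcal M\lesssim A^{9/20}\mathcal M .\qedhere
\]
\end{proof}

\section{Decomposition near a Multi-soliton}\label{sec:dec}

Throughout this section $\xi$ is close to $\xi^*$, and all $a_j$ are comparable to a small number $\sigma$. Thus $\eps_j\simeq\sigma^2$.

\subsection{Profiles}

Use the coordinate $z$ centered at $\xi_j$, with an orthonormal frame depending smoothly on $\xi_j$. We denote by $\partial_{\xi_j^i}$ the derivative along the $i$-th vector of this frame. Fix $r_*$ so small that the sets $\{|z|\le2r_*\}$ for different $j$ are disjoint, and let $B_j=\{|z|\le r_*\}$. For a function $\phi$ on $\R^3$ put
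\[
\phi^{[j]}=\eps_j^{-3/2}\phi(z/\eps_j)\,\chi(z/r_*).
\]
Recall that $W_{\eps_j}(z)=a_j(a_j^4/3+|z|^2)^{-1/2}$, and define
\begin{gather*}
S_j=\Omega^{-1/2}W_{\eps_j}(z),\qquad Q_j=\Omega^{-1/2}\big(W_{\eps_j}(z)-W_{\eps_j}(2)\big),\\
\Phi_j=\partial_{a_j}Q_j,\qquad\bQ=\sum_jQ_j,\qquad\bL=L-5\sum_jS_j^4 .
\end{gather*}
By \eqref{conf}, $LQ_j=S_j^5$. On $B_j$ we have $S_j\simeq\sigma/(\eps_j+r_j)$. Elsewhere $S_j\lesssim\sigma e^{-r_j/2}$, while $Q_j$ and its derivatives decay like $e^{-3r_j/2}$. It follows that
\begin{equation}\label{basic}
\|S_j^4\|_{6/5}\lesssim\sigma,\quad\int_{B_j}S_j^4\lesssim\sigma^2,\quad|\Phi_j|\lesssim S_j/\sigma,\quad|\Phi_j-\partial_{a_j}S_j|\lesssim1 .
\end{equation}

We compare these profiles with their tails. Note that $G_{1/2}=\Omega^{-1/2}(|z|^{-1}-\frac12)$. The function $b(r)=W_{\eps_j}(r)-a_j/r$, together with $rb'$, $r^2b''$ and $a_j\partial_{a_j}b$, is bounded by a multiple of
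\[
\sigma\eps_j^2\,r^{-1}(\eps_j+r)^{-2},
\]
whose norm in $L^2(\R^3)$ is $O(\sigma^2)$. We have $Q_j-a_jG^j_{1/2}=\Omega^{-1/2}(b(|z|)-b(2))$. The $j$-th term of $\bW_{a,\xi}-\Psi_a$ is $r_jG_\mu(r_j)b(r_j)$, and $rG_\mu(r)=1+O(r)$. Hence
\begin{equation}\label{tails}
\|Q_j-a_jG^j_{1/2}\|+\sigma\|\Phi_j-G^j_{1/2}\|+\|\bW_{a,\xi}-\bQ-D_a\|_L\lesssim\sigma^2 .
\end{equation}

Differentiating the explicit formulas gives
\begin{equation}\label{derivs}
\begin{gathered}
\partial_{a_j}\Phi_j=\phi_0^{[j]}+O_2(\sigma),\qquad a_j\partial_{\xi_j^i}\Phi_j=\phi_i^{[j]}+O_2(\sigma),\\
\partial_{\xi_j^i}Q_j=-(\partial_iW)^{[j]}+O_2(\sigma).
\end{gathered}
\end{equation}
Here $\phi_0$ is defined by $\partial_a^2W_\eps=\eps^{-3/2}\phi_0(\cdot/\eps)$, with $\eps=a^2/3$. It is radial and $O(|x|^{-3})$, because the tail $a/|z|$ is linear in $a$. The other profiles are $\phi_i=2(\frac32+x\cdot\nabla)\partial_iW$. We also need
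\[
\phi_i'=\frac{V\partial_iW}{\la V\partial_iW,\partial_iW\ra}-\frac{\partial_iW}{\|\partial_iW\|^2}.
\]
All seven functions $\phi_0,\phi_i,\phi_i'$ are test profiles. For $\phi_i$ this uses the antisymmetry of $\frac32+x\cdot\nabla$. Let $\mathcal A$ be the set of these seven functions.

\begin{lem}[Expansions]\label{lem:exp}
Let $w=\bQ+g$ with $\|g\|_L\lesssim\sigma$. Put $\mathcal U=J(w)-\frac N3\int_{\R^3} W^6$ and $\Gamma=\Gamma(\frac12)$. Then
\begin{align}
&\|J'(w)-\bL g\|_{6/5}\lesssim\sigma^2,\label{E0}\\
&2\mathcal U=\la\bL g,g\ra+4\pi\,\Gamma a\cdot a+O(\sigma^3),\label{E1}\\
&\la J'(w),\Phi_j\ra=4\pi(\Gamma a)_j+O\Big(\sigma^2+\sigma^{-1}\sum_k\int S_k^4g^2\Big).\label{E2}
\end{align}
\end{lem}

\begin{proof}
On $B_j$ we have $\bQ=S_j-(\Gamma a)_j+O(\sigma r_j+\sigma^5)$. Since $r_jS_j\lesssim\sigma\lesssim S_j\lesssim\sigma^{-1}$ there,
\[
J'(\bQ)=\sum_kS_k^5-\bQ^5=5(\Gamma a)_jS_j^4+O(\sigma^2S_j^3)\quad\text{on }B_j .
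\]
Outside these balls $|J'(\bQ)|\lesssim\sigma^5e^{-5r_1/2}$. So $\|J'(\bQ)\|_{6/5}\lesssim\sigma^2$. In the same way $\|\bQ^4-\sum S_k^4\|_{3/2}\lesssim\sigma^2$. Therefore
\begin{equation}\label{Jp}
J'(w)=J'(\bQ)+\bL g+O\Big(\sum_kS_k^3g^2+|g|^5\Big)+O_{L^{6/5}}(\sigma^3),
\end{equation}
which gives \eqref{E0}.

The identity $\int W_\eps^5\,dz=4\pi a$ gives $\int_{B_j}5S_j^4\partial_{a_j}S_j=4\pi+O(\sigma^2)$. With \eqref{basic} we get
\[
\partial_{a_j}J(\bQ)=\la J'(\bQ),\Phi_j\ra=4\pi(\Gamma a)_j+O(\sigma^3).
\]
As $a\to0$ along a ray, $J(\bQ)\to\frac N3\int W^6$. Integration along that ray proves \eqref{E1} for $g=0$, and Taylor's formula proves it in general.

Finally, $L\Phi_j=5S_j^4\partial_{a_j}S_j$. So $|\bL\Phi_j|\lesssim\sum_kS_k^4$ and $\la\bL g,\Phi_j\ra=O(\sigma^2)$. Pairing \eqref{Jp} with $\Phi_j$, and using $|\Phi_j|\lesssim S_j/\sigma$, yields \eqref{E2}.
\end{proof}

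\subsection{Modulation}

Let $e_{j,0}=\eps_j\partial_{\eps_j}Q_j$ and $e_{j,i}=\eps_j\partial_{\xi_j^i}Q_j$. We decompose
\begin{equation}\label{orth}
w=\bQ_{a,\xi}+g,\qquad\la g,Le_{j,i}\ra=0\quad(1\le j\le N,\ 0\le i\le3).
\end{equation}
From now on
\[
\sigma=\|w\|,\qquad f=g-D_a,\qquad n=\|f\|_L+\|w_s+\gamma w\|+|a^\perp| ,
\]
where $\mu,\gamma,c$ are evaluated at the current $\xi$. We take $\delta_1$ small, and then $\rho_1\ll\delta_1$.

\begin{lem}\label{lem:mod}
Let $\delta\le\delta_1$ and $\rho\le\rho_1$. Every state in $\cT(\delta,\rho)$ has a unique decomposition \eqref{orth} with $g$ small and $\xi$ near $\xi^*$. The parameters depend continuously on $w$, and
\[
a_j\simeq\sigma,\qquad n\lesssim\delta\sigma+\sigma^2,\qquad\|g\|_L+\|w_s\|\lesssim\sigma,\qquad w=\Psi_a+f+O_2(\sigma^2).
\]
Along a solution in $\cT(\delta_1,\rho_1)$ the parameters are $C^1$, and
\begin{gather}
|\dot\sigma|+|\dot\eps_j|+|\dot\xi_j|\lesssim\sigma,\label{speed}\\
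\dot\xi_j^i=\|\partial_iW\|^{-2}\la w_s,\partial_{\xi^i_j}Q_j\ra-\la w_s,\phi_i'^{[j]}\ra+O(\sigma^2).\label{xidot}
\end{gather}
Such a solution extends beyond any finite time up to which it stays in $\cT(\delta_1,\rho_1)$.
\end{lem}

\begin{proof}
Up to $O(\sigma^2)$, the Gram matrix $\la Le_{j,i},e_{k,l}\ra$ is diagonal, with the positive entries $\la V\Lambda W,\Lambda W\ra$ and $\la V\partial_iW,\partial_iW\ra$. The derivatives of the $e_{j,i}$ under $\eps_j\partial_{\eps_j}$ and $\eps_j\partial_{\xi_j}$ are bounded in $H^1$. So the implicit function theorem applies with uniform constants. It gives uniqueness too, since sums of bubbles that are close in $H^1$ have close normalized parameters.

Start from the parameters in the definition of $\cT(\delta,\rho)$. By \eqref{tails}, $w-\bQ=D_a+O_{H^1}(\delta|a|+|a|^2)$. Also
\begin{equation}\label{Dproj}
|\la D_a,Le_{j,i}\ra|\le\|D_a\|_\infty\|Le_{j,i}\|_1\lesssim|a|^2 .
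\end{equation}
Thus $\log\eps_j$ changes by $O(\delta|a|+|a|^2)$, and $\xi_j$ by $\eps_j$ times this amount. The stated bounds follow from \eqref{tails}.

Differentiating \eqref{orth} gives a linear system for $\dot\eps_j/\eps_j$ and $\dot\xi^i_j/\eps_j$. Its matrix is the Gram matrix plus $O(\sigma)$, and its right side is $\la w_s,Le_{j,i}\ra$. We have $\|Le_{j,i}\|\lesssim\eps_j^{-1}$, and $\eps_jLe_{j,i}=-(V\partial_iW)^{[j]}+O_2(\sigma)$ for $i\ge1$. Together with \eqref{derivs} and $|\dot\sigma|\le\|w_s\|$, this gives \eqref{speed} and \eqref{xidot}.

By \eqref{speed}, $\sigma$ is bounded below on bounded intervals. There $(w,w_s)$ stays within $O(\rho_1)\le\eta_0$ of a compact set of states $(\bQ,0)$, so the solution extends.
\end{proof}

\subsection{Bound states}

Define
\[
y_j^\pm=\la w_s,Y^{[j]}\ra\pm\frac\nu{\eps_j}\la g,Y^{[j]}\ra .
\]
Since $\|Y^{[j]}\|_{6/5}\lesssim\eps_j$ and $\|Y^{[j]}\|_1\lesssim\eps_j^{3/2}$, we have $|y^\pm|\lesssim n+\sigma^2$.

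\begin{lem}\label{lem:y}
Along a solution in $\cT(\delta_1,\rho_1)$,
\begin{equation}\label{ypm}
\dot y_j^\pm=\pm\frac\nu{\eps_j}y_j^\pm+O(1).
\end{equation}
Consequently $|y^-(s)|\le|y^-(0)|e^{-2s}+C\sigma(s)^2$. If the solution is trapped, then $|y^+(s)|\lesssim\sigma(s)^2$ for all $s$.
\end{lem}

\begin{proof}
We have $\bL Y^{[j]}=-\nu^2\eps_j^{-2}Y^{[j]}+O_2(1)$ and $\|Y^{[j]}\|_6\lesssim\eps_j^{-1}$. By \eqref{speed}, $\|\partial_sY^{[j]}\|\lesssim\sigma/\eps_j$. So \eqref{eqw} and \eqref{E0} give
\[
\frac d{ds}\la w_s,Y^{[j]}\ra=\nu^2\eps_j^{-2}\la g,Y^{[j]}\ra+O(1).
\]
On $B_j$, $\partial_s\bQ=-(\dot\eps_j\Lambda W+\dot\xi_j\cdot\nabla W)^{[j]}+O(1)$ pointwise. As $Y$ is orthogonal to the kernel of $\cL$, we get $\la\partial_s\bQ,Y^{[j]}\ra=O(\eps_j)$. Also $\|\partial_s(\eps_j^{-1}Y^{[j]})\|_{6/5}\lesssim\sigma/\eps_j$. Therefore
\[
\frac d{ds}\big(\eps_j^{-1}\la g,Y^{[j]}\ra\big)=\eps_j^{-1}\la w_s,Y^{[j]}\ra+O(1),
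\]
and \eqref{ypm} follows.

For $C$ large, $|y^-(0)|e^{-2s}+C\sigma^2$ is a supersolution of the resulting differential inequality for $|y^-|$. For the unstable modes, $r=|y^+|/\sigma^2$ satisfies $\dot r\ge\sigma^{-2}(C^{-1}r-C)$. If $r$ ever exceeds $2C^2$, it grows from then on at an exponential rate $\gtrsim\rho_1^{-2}$. This contradicts $r\lesssim\sigma^{-1}\lesssim\sigma(0)^{-1}e^{Cs}$.
\end{proof}

\subsection{Decomposition into channels}

\begin{lem}[Coercivity]\label{lem:coer}
In $\cT(\delta_1,\rho_1)$,
\[
2\mathcal U-\omega\sigma^2=\la(\bL-\omega)f,f\ra+4\pi\,\Gamma(\mu)a\cdot a+O(\sigma^3),
\]
and
\[
\la(\bL-\omega)f,f\ra\ge C^{-1}\|f\|_L^2-C\big(|y^+|^2+|y^-|^2+\sigma^4\big).
\]
\end{lem}

\begin{proof}
Using $g=f+D_a$ and \eqref{green}, we compute
\begin{align*}
\|g\|_L^2-\omega\|f+\Psi_a\|^2&=\la(L-\omega)f,f\ra-\omega\la\Psi_a,\Psi_a-D_a\ra\\
&=\la(L-\omega)f,f\ra-4\pi\big(\Gamma(\tfrac12)-\Gamma(\mu)\big)a\cdot a .
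\end{align*}
By \eqref{basic}, $\int S_j^4(g^2-f^2)=O(\sigma^3)$. Now \eqref{E1} gives the identity.

For the inequality, choose a partition $\sum_{j=0}^N\eta_j^2=1$ adapted to the $N$ solitons and the free channel. For $j\ge1$ we require $\eta_j=1$ for $r_j\le\sigma^{3/2}$ and $\eta_j=0$ for $r_j\ge\sigma$. We can arrange that all gradients are $O((r_j|\log\sigma|)^{-1})$ near $\xi_j$. By the localization formula and Hardy's inequality,
\[
\la(\bL-\omega)f,f\ra=\sum_{j=0}^N\la(\bL-\omega)\eta_jf,\eta_jf\ra+o(1)\|f\|_L^2,\qquad\|f\|_L^2\le\sum_{j=0}^N\|\eta_jf\|_L^2 ,
\]
where $o(1)\to0$ as $\sigma\to0$.

On the support of $\eta_0$ the potential is $o(1)$ in $L^{3/2}$, and $L-\omega\ge4\mu^2L$. For $j\ge1$ we have $\|\eta_jf\|\lesssim\sigma\|f\|_L$, and the other potentials are negligible. So \eqref{conf} and a rescaling reduce the $j$-th term to \eqref{coer}. In the projections that appear there, we may replace $\eta_jf$ by $f$ at a cost $o(1)\|f\|_L$. We may then replace $f$ by $g$ at a cost $O(\sigma^2)$, as in \eqref{Dproj}. Finally we use \eqref{orth} and $2\nu\eps_j^{-1}\la g,Y^{[j]}\ra=y_j^+-y_j^-$.
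\end{proof}

\section{Local Decay near the Solitons}\label{sec:loc}

The errors in Section \ref{sec:boot} are controlled by
\[
\ell=\sum_j\Big[\Big(\int S_j^4g^2\Big)^{1/2}+\sum_{\phi\in\mathcal A}|\la w_s,\phi^{[j]}\ra|\Big],\qquad\fe=\sigma^{1/2}+\frac\ell\sigma .
\]
Pointwise in time we only know $\ell\lesssim\sigma$. Integration in time gains a power of $\sigma$.

\begin{prop}\label{prop:loc}
There is $\beta\in(0,\frac12)$ such that, if a solution stays in $\cT(\delta_1,\rho_1)$ on an interval $I$ with $|I|\le1$, then
\[
\int_I\fe\,ds\lesssim\sigma(\inf I)^\beta .
\]
\end{prop}

\begin{proof}
By \eqref{speed}, $\sigma$ is constant on $I$ up to a bounded factor. Let $A=\sigma(\inf I)^{-\alpha}$ and $K=A^2$, where $\alpha>0$ is a small absolute constant. Fix $j$ and $s_0\in I$, and put $\eps=\eps_j(s_0)$. Consider a window $[s_0,s_0+T\eps]\subset I$ with $1\le T\le A$.

\emph{Passage to the rest frame.} Use the coordinate $z$ centered at $\xi_j(s_0)$, and set
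\[
x=z/\eps,\qquad t=(s-s_0)/\eps,\qquad U=\eps^{1/2}\Omega^{1/2}w,\qquad G=\eps^{1/2}\Omega^{1/2}g .
\]
Extended by zero, $G$ satisfies $\|\nabla G\|\lesssim\sigma$ on $\R^3$. By \eqref{conf},
\[
U_{tt}-\Delta U-U^5=(\Omega^{-2}-1)(\Delta U+U^5)-\eps U_t .
\]
On $\{|x|\le2K\}$ we have $\|U_t\|\lesssim\sigma$, and the right side is $O(K^C\sigma^2)$ in $H^{-1}$.

During the window, $\eps_j$ and $\xi_j$ move by $O(A\sigma\eps)$, by \eqref{speed}. Taylor's formula in the parameters gives
\begin{equation}\label{UW}
U-W=G+\zeta+O(K^C\sigma^2)\quad\text{in }H^1(|x|\le2K).
\end{equation}
Here $\zeta(t)\in\ker\cL$, $\zeta(0)=0$ and $\|\nabla\zeta\|\lesssim A\sigma$. The error includes the tails of the other solitons, which have size $\eps^{1/2}\sigma$ in these variables. In the same way, \eqref{orth} gives $\|\Pi\sqrt VG\|\lesssim A\sigma^2$.

\emph{Reduction to the linear equation.} The function $h_1=\chi_K(U-W)$ satisfies $\|\nabla h_1\|\lesssim A\sigma$ and
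\[
\partial_{tt}h_1+\cL h_1=F_1+F_2,\qquad\|F_1\|\lesssim A\sigma/K,\qquad\|F_2\|_{H^{-1}}\lesssim K^C\sigma^2 .
\]
The term $F_1$ is the commutator with $\chi_K$. The term $F_2$ contains the error above and the terms of order at least two in $U-W$, which we estimate in $L^{6/5}\subset H^{-1}$.

Let $h$ be the mollification of $h_1$ in $x$ at scale $1/K$. The commutator of the mollifier with $V$ contributes $O_2(K^{-1}\|\nabla h_1\|)$. Hence $h_{tt}+\cL h=F$ with
\[
\|F\|_{L^1L^2}\lesssim A\big(A\sigma/K+K^{C+1}\sigma^2\big)\lesssim\sigma ,
\]
provided $\alpha$ is small. From \eqref{UW} and $\|\sqrt V\|_{L^3(|x|>K)}\lesssim K^{-1}$,
\[
\sqrt Vh=\sqrt V(G+\zeta)+O_2(\sigma/A).
\]
Since $\zeta\perp Y$ and $\zeta(0)=0$, the quantity $\mathcal M$ of Theorem \ref{thm:lin} is $O(\sigma)$. Moreover, for $\phi\in\mathcal A$,
\[
\sqrt VG=\Pi^\perp\sqrt Vh+O_2(\sigma/A),\qquad\la w_s,\phi^{[j]}\ra=\la h_t,\phi\ra+O(\sigma/A).
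\]
In the second relation, the cutoff costs $K^{-1/2}\sigma$, the mollifier costs $K^{-1}\sigma$, and the motion of the parameters costs $A\sigma^2$.

\emph{Summation.} We have $\int S_j^4g^2\simeq\|\sqrt VG\|^2$. By Theorem \ref{thm:lin}, the square of the $j$-th term of $\ell$ has integral $\lesssim\eps A^{9/10}\sigma^2$ in $s$ over the window. This bound is trivial for $T<1$. We can cover $I$ by $O(1/(A\eps))$ windows, so
\[
\int_I\ell^2\,ds\lesssim A^{-1/10}\sigma^2 .
\]
The Cauchy-Schwarz inequality gives the result with $\beta=\alpha/20$.
\end{proof}

\section{Bootstrap Argument}\label{sec:boot}

In this section $w$ is a solution in $\cT(\delta_1,\rho_1)$. By \eqref{speed}, $|\dot a_j|\lesssim1$. So \eqref{derivs} gives
\begin{equation}\label{Phis}
|\la w_s,\partial_s\Phi_j\ra|\lesssim\ell+\sigma^2\lesssim\sigma\fe .
\end{equation}
The pairings that we differentiate below are $C^1$. Indeed $w_s\in C(L^2)\cap C^1(H^{-1})$, and the test functions lie in $C(H^1)\cap C^1(L^2)$.

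\subsection{The leading mode}

Set
\[
\psi=\frac{\Psi_c}{\|\Psi_c\|},\qquad\psi^\sharp=\frac{\sum_jc_j\Phi_j+D_c}{\|\Psi_c\|},\qquad p=\la w,\psi^\sharp\ra,\qquad q=\la w_s,\psi^\sharp\ra .
\]
By \eqref{tails}, $\psi^\sharp=\psi+O_2(\sigma)$.

\begin{lem}\label{lem:pq}
We have $\dot p=q+O(\sigma\fe)$ and $\dot q=-q-\omega p+O(\sigma\fe)$. Consequently $p_+=q+(1-\gamma)p$ and $p_-=q+\gamma p$ satisfy
\begin{equation}\label{ppm}
\dot p_+=-\gamma p_++O(\sigma\fe),\qquad\dot p_-=-(1-\gamma)p_-+O(\sigma\fe).
\end{equation}
Moreover $|p_-|\lesssim n$, and $p_+=2\mu|a|\|\Psi_c\|+O(n+\sigma^2)\simeq\sigma$.
\end{lem}

\begin{proof}
Differentiating $c$, $\mu$ and $D_c$ produces terms $O_2(\sigma)$ in $\partial_s\psi^\sharp$. Outside $B_j$, $\partial_s\Phi_j$ is also $O_2(\sigma)$. On $B_j$ we have $|\partial_s\Phi_j|\lesssim\sigma(\eps_j+r_j)^{-2}$, which is $O(\sigma)$ in $L^{4/3}$, while $\|w\|_{L^4(B_j)}\lesssim\sigma^{1/2}$. So $\la w,\partial_s\psi^\sharp\ra=O(\sigma^{3/2})$, and the first equation follows.

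By \eqref{Phis}, $\dot q=-q-\la J'(w),\psi^\sharp\ra+O(\sigma\fe)$. From \eqref{E0}, \eqref{basic} and \eqref{green},
\[
\la J'(w),D_c\ra=\omega\la g,\Psi_c\ra+O(\sigma^2).
\]
From \eqref{E2}, \eqref{green} and $\Gamma(\mu)c=0$,
\[
\sum_jc_j\la J'(w),\Phi_j\ra=4\pi\,\Gamma(\tfrac12)c\cdot a+O(\sigma\fe)=\omega\Big\la\sum_ja_jG^j_{1/2},\Psi_c\Big\ra+O(\sigma\fe).
\]
Adding these and using \eqref{tails} gives $\la J'(w),\psi^\sharp\ra=\omega p+O(\sigma\fe)$.

Equations \eqref{ppm} follow from $\omega=\gamma(1-\gamma)$ and $|\dot\gamma|\lesssim\sigma$. The last statements follow from Lemma \ref{lem:mod} and $p_+=2\mu p+p_-$.
\end{proof}

\subsection{Virial inequality and Lyapunov functional}

Let
\[
X=g+\sum_ja_j\Phi_j,\qquad\mathcal V=\la X,w_s\ra .
\]
By \eqref{tails}, $\mathcal V=\la w,w_s\ra+O(\sigma^3)$.

\begin{lem}\label{lem:vir}
We have $\dot{\mathcal V}\le\|w_s\|^2-\mathcal V-2\mathcal U+C\sigma^2\fe$.
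\end{lem}

\begin{proof}
By \eqref{eqw}, $\dot{\mathcal V}=\la X_s,w_s\ra-\mathcal V-\la J'(w),X\ra$. Lemma \ref{lem:exp} gives
\[
\la J'(w),X\ra=\la\bL g,g\ra+4\pi\,\Gamma(\tfrac12)a\cdot a+O(\sigma^3+\ell^2)=2\mathcal U+O(\sigma^2\fe).
\]
Since $X=w+\sum_j(a_j\Phi_j-Q_j)$,
\[
X_s=w_s+\sum_j\big(a_j\partial_s\Phi_j-\dot\xi_j\cdot\partial_{\xi_j}Q_j\big).
\]
By \eqref{Phis}, the terms $a_j\partial_s\Phi_j$ contribute $O(\sigma^2\fe)$. By \eqref{xidot}, $-\dot\xi_j^i\la\partial_{\xi_j^i}Q_j,w_s\ra$ is a nonpositive number plus $O(\sigma^2\fe)$.
\end{proof}

Let $\eta>0$ be a small constant, fixed in the next proof. Put $\bar\gamma=\gamma(\xi^*)+2\eta$ and $\bar\mu=\frac12-\bar\gamma$; both are positive. We take $\rho_1$ so small that $\eta\le\bar\gamma-\gamma\le3\eta$ throughout. Define
\begin{gather*}
\mathcal F=\tfrac12\|w_s\|^2+\mathcal U+\bar\gamma\mathcal V-\bar\gamma\bar\mu\sigma^2,\qquad
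\mathcal F_0=\tfrac12q^2+\tfrac12\omega p^2+\bar\gamma pq-\bar\gamma\bar\mu p^2,\\
\mathcal D=\mathcal F-\mathcal F_0+p_-^2 .
\end{gather*}

\begin{lem}\label{lem:lyap}
If $\eta$ is small, then $\dot{\mathcal D}\le-2\bar\gamma\mathcal D+C\sigma^2\fe$ and
\[
C^{-1}n^2-C\big(|y^+|^2+|y^-|^2+\sigma^3\big)\le\mathcal D\le C(n^2+\sigma^3).
\]
\end{lem}

\begin{proof}
Combine \eqref{energy}, Lemma \ref{lem:vir} and $\frac d{ds}\sigma^2=2\mathcal V+O(\sigma^3)$. Since $\bar\gamma+\bar\mu=\frac12$,
\begin{align*}
\dot{\mathcal F}+2\bar\gamma\mathcal F&\le-2\bar\mu\big(\|w_s\|^2+2\bar\gamma\mathcal V+\bar\gamma^2\sigma^2\big)+C\sigma^2\fe\\
&\le-2\bar\mu\|w_s+\bar\gamma w\|^2+C\sigma^2\fe .
\end{align*}
With Lemma \ref{lem:pq}, the same computation gives
\[
\dot{\mathcal F}_0+2\bar\gamma\mathcal F_0=-2\bar\mu(q+\bar\gamma p)^2+O(\sigma^2\fe).
\]
We have $(q+\bar\gamma p)^2\le\|w_s+\bar\gamma w\|^2+C\sigma^3$. Also $1-\gamma\ge\bar\gamma$ in \eqref{ppm}. This proves the differential inequality.

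Let $P$ be the orthogonal projection of $L^2(\HH)$ onto $\{\psi\}^\perp$. Completing the squares,
\[
2(\mathcal F-\mathcal F_0)=\|P(w_s+\bar\gamma w)\|^2+(2\mathcal U-\omega\sigma^2)-(\mu^2-\bar\mu^2)\|Pw\|^2+O(\sigma^3).
\]
By Lemma \ref{lem:mod}, $\|Pw\|\lesssim\|f\|_L+|a^\perp|+\sigma^2$. Furthermore $0\le\mu^2-\bar\mu^2\le3\eta$, and
\[
\|w_s+\gamma w\|\lesssim|p_-|+\|P(w_s+\bar\gamma w)\|+\|Pw\|+\sigma^2 .
\]
The constants in Lemmas \ref{lem:perron} and \ref{lem:coer} do not depend on $\eta$. For $\eta$ small, these two lemmas give both bounds on $\mathcal D$.
\end{proof}

\begin{prop}\label{prop:boot}
There is $\beta_0>0$ such that, while a solution stays in $\cT(\delta_1,\rho_1)$,
\begin{gather}
\sigma(s)\simeq\sigma(0)\exp\Big(-\int_0^s\gamma\Big),\qquad\dist(\xi(s),\xi(0))\lesssim\sigma(0),\label{b1}\\
\frac{n(s)}{\sigma(s)}\lesssim\Big(\frac{n(0)}{\sigma(0)}+\sigma(0)^{\beta/2}\Big)e^{-\beta_0s}+\frac{|y^+(s)|}{\sigma(s)} .\label{b2}
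\end{gather}
\end{prop}

\begin{proof}
By Lemma \ref{lem:pq},
\begin{equation}\label{logp}
\frac d{ds}\log p_+=-\gamma+O(\fe).
\end{equation}
Proposition \ref{prop:loc} and the smallness of $\rho_1$ give $\sigma(s)\lesssim\sigma(0)e^{-\gamma(\xi^*)s/2}$. Applying that proposition again, the integral of $\fe$ over a unit interval starting at $s$ is $\lesssim\sigma(0)^\beta e^{-\beta\gamma(\xi^*)s/2}$. So $\fe$ is integrable, and \eqref{b1} follows from \eqref{logp} and \eqref{speed}.

Since $|\mathcal D|\lesssim p_+^2$, Lemma \ref{lem:lyap} and \eqref{logp} give
\[
\frac d{ds}\frac{\mathcal D}{p_+^2}\le-2(\bar\gamma-\gamma)\frac{\mathcal D}{p_+^2}+C\fe .
\]
As $\bar\gamma-\gamma\ge\eta$, integration yields
\[
\frac{\mathcal D}{p_+^2}(s)\le C\Big(\frac{n(0)^2}{\sigma(0)^2}+\sigma(0)\Big)e^{-2\eta s}+C\int_0^se^{-2\eta(s-s')}\fe(s')\,ds' .
\]
Now use the lower bound for $\mathcal D$, and the bound for $y^-$ in Lemma \ref{lem:y}. Since $\sigma(s)\gtrsim\sigma(0)e^{-s}$, we obtain \eqref{b2} for $\beta_0$ small.
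\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A trapped solution is global by Lemma \ref{lem:mod}, and $|y^+|\lesssim\sigma^2$ by Lemma \ref{lem:y}. So \eqref{b2} gives $n\lesssim\sigma e^{-\beta_0s}$, after decreasing $\beta_0$ if necessary.

By \eqref{speed} and the exponential decay of $\sigma$, $\xi(s)$ has a limit $\xi^\infty$, with $\dist(\xi(s),\xi^\infty)\lesssim\sigma(s)$. The limit is admissible since $\rho_1$ is small. Integrating \eqref{logp},
\[
p_+(s)=p_\infty e^{-\gamma_\infty s}\big(1+O(e^{-\beta_0s})\big),\qquad p_\infty\simeq\sigma(0).
\]
We have $a=|a|c(\xi)+O(n)$, so the formula for $p_+$ in Lemma \ref{lem:pq} gives the expansion of $a(s)$. Finally, \eqref{tails} shows that $\|w-\bW_{a,\xi}\|_{H^1}\lesssim n+\sigma^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
Take $\delta_0\ll\delta_1$, and then $\rho_0\ll\rho_1$ with $\rho_0^{\beta/2}\ll\delta_0$. The parameters $a,\xi$, and hence the functions $Y^{[j]}$, depend only on $w_0$. Adding $\sum b_jY^{[j]}$ to $w_1$ adds $b_j\|Y^{[j]}\|^2\simeq b_j$ to $y_j^+(0)$. So we can parametrize the corrections by $y^+(0)$, which we let range over the closed ball of radius $\delta_0\sigma(0)$. For these data $|b|\lesssim\delta_0\sigma(0)$ and $n(0)\lesssim\delta_0\sigma(0)$.

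Suppose that a solution stays in $\cT(\delta_1,\rho_1)$ and satisfies $|y^+|\le\delta_0\sigma$ on some interval $[0,s_*)$. By Proposition \ref{prop:boot} and \eqref{tails}, it stays in $\cT(C\delta_0,C\rho_0)$ there. This improves the first assumption. By Lemma \ref{lem:mod} and continuity, the solution can therefore neither cease to exist nor leave $\cT(\delta_1,\rho_1)$ while $|y^+|\le\delta_0\sigma$.

At a time when $|y^+|=\delta_0\sigma$, \eqref{ypm} and \eqref{speed} give
\[
\frac d{ds}\frac{|y^+|^2}{\sigma^2}\ge\frac{C^{-1}\delta_0^2-C\delta_0\sigma}{\sigma^2}-C\delta_0^2>0 .
\]
Assume that every solution in the family reaches $|y^+|=\delta_0\sigma$. By this transversality, the first such time $s_*$ depends continuously on $y^+(0)$. It vanishes on the boundary sphere. Then
\[
\frac{y^+(0)}{\delta_0\sigma(0)}\longmapsto\frac{y^+(s_*)}{\delta_0\sigma(s_*)}
\]
is a retraction of the unit ball onto its boundary, which is impossible. Hence some solution in the family is trapped. The last assertion follows from the bound $|y^+(0)|\lesssim\sigma(0)^2$ for trapped solutions.
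\end{proof}

\section{Scattering}\label{sec:scat}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
By finite speed of propagation, $w(s)$ is supported in $B(o,r_0+s)$. For $t\ge T_0:=2\cosh r_0$, $u$ therefore vanishes near the hyperboloid $s=0$, and its extension by zero solves \eqref{nlw}. Lemma \ref{lem:comp} with $F=w^5$ shows that $(u,u_t)\in C([T_0,\infty);\dot H^1\times L^2)$, with locally finite $L^5_tL^{10}_x$ norm.

\emph{Away from the solitons.} On a ball of $\HH$ at positive distance from the centers, $(w,w_s)$ has norm $O(\sigma)$ in $H^1\times L^2$. By \eqref{stri} and finite speed of propagation, $w$ is $O(\sigma)$ in $L^5L^{10}$ on the domain of dependence of such a ball. Apply Lemma \ref{lem:comp} and a finite covering. If $\mathcal C\subset\HH$ is compact and stays away from the centers, then on the cone over $\mathcal C$,
\begin{equation}\label{away}
\|\nabla_{t,x}u\|_{L^\infty_tL^2_x(T\le t\le2T)}+\|u\|_{L^5_tL^{10}_x(T\le t\le2T)}\lesssim_{\mathcal C}\sigma(\log T),
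\end{equation}
whenever $T\ge T_0$ and the right side is small depending on $\mathcal C$.

\emph{The radiation.} Fix $\kappa_1<\kappa_2<1$, with $\kappa_1$ larger than all the soliton speeds. Let $\Theta(x/t)$ be smooth, equal to $0$ for $|x|\le\kappa_1t$ and to $1$ for $|x|\ge\kappa_2t$. The function $\phi=\Theta u$ solves
\[
\phi_{tt}-\Delta\phi=\phi^5+F,\qquad F=[\partial_{tt}-\Delta,\Theta]u+(\Theta-\Theta^5)u^5 .
\]
By \eqref{away} and H\"older's inequality, $\|F\|_{L^1L^2(T\le t\le2T)}\lesssim\sigma(\log T)$. The sum over dyadic $T$ is $O(\sigma(0))$. By \eqref{away} and the support property, the data of $\phi$ at $T_0$ have energy norm $\lesssim_{r_0}\sigma(0)$. The small data theory for \eqref{nlw} now gives a free wave $u_L$ with $\|\nabla_{t,x}(\phi-u_L)(t)\|\to0$.

\emph{Near a soliton.} For large $t$, the time-like curve $e^s\xi_j(s)$ meets the slice at time $t$ in a single point $(t,x_j(t))$, say for $s=s_j$. By Theorem \ref{thm:main},
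\[
x_j(t)=v_jt+O(t^{1/2+\mu}),\qquad\lambda:=e^{s_j}\eps_j(s_j)=(1+o(1))\lambda_j(t).
\]
Let $r=\dist(y,\xi_j(s_j))$ and $Z=e^{s/2}W_\lambda(e^s\sinh r)$. This is the exact traveling wave of scale $\lambda$ centered on the ray through $(t,x_j(t))$, written in the variables of \eqref{eqw}. At $s=s_j$, the difference $(w-Z,w_s-Z_s)$ is $O(\sigma)$ in $H^1\times L^2$ on a small fixed ball $\{r\le r_1\}$.

Consider the domain of dependence of this ball with its center removed,
\[
\mathcal E=\{|s-s_j|<r<r_1-|s-s_j|\}.
\]
With $\eps=\eps_j(s_j)$ we have $Z\lesssim\eps^{1/2}(\eps+r)^{-1}$ on $\mathcal E$, so
\[
\|Z\|_{L^5L^{10}(\mathcal E)}^5\lesssim\int_\R\eps^{5/2}(\eps+|s|)^{-7/2}\,ds\lesssim1 .
\]
Divide time into boundedly many intervals on which this norm is small. On each of them apply \eqref{stri} to $w-Z$, with the source restricted to $\mathcal E$. We obtain $\|w^5-Z^5\|_{L^1L^2(\mathcal E)}\lesssim\sigma(s_j)$.

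The slice at time $t$ is uniformly space-like near $x_j(t)$ and passes through the vertex of $\mathcal E$. So its part with $0<|x-x_j(t)|\le\kappa_0t$ lies in $\mathcal E$, for a fixed $\kappa_0>0$. By Lemma \ref{lem:comp}, $u-e^{-s/2}Z$ tends to zero in energy on that part. Since $\xi_j(s_j)\to\xi_j^\infty$ and $\lambda/\lambda_j(t)\to1$, we may replace the data of $e^{-s/2}Z$ by $(U_j,-v_j\cdot\nabla U_j)$.

It remains to add the three regions. In the rest of $\{|x|\le\kappa_2t\}$, the energy of $u$ tends to zero by \eqref{away}. The energy of $u_L$ in $\{|x|\le\kappa_2t\}$ tends to zero. So does the energy of $U_j$ outside $\{|x-x_j(t)|\le\kappa_0t\}$, because $\lambda_j(t)/t\to0$. These statements give the decomposition.
\end{proof}

\end{document}
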